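# Ooguri–Vafa integrality for holomorphic discs in symplectic Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Ooguri–Vafa multiple cover formula for Fukaya's count of holomorphic discs, for every closed oriented Maslov-zero Lagrangian $L$ in a closed symplectic six-manifold. The superpotential is a sum of dilogarithms with coefficients in $\mathbb Z[1/h]$, where $h$ is the order of the torsion of $H_1(L;\mathbb Z)$. This proves Fukaya's rationality conjecture, and his integrality conjecture for integral homology spheres. For rational homology spheres we trace the remaining denominators to the linking form, and we give a projective example in which they occur.

## 1. Results

Let $(M,\omega)$ be a closed symplectic six-manifold. Let $L\subset M$ be a closed connected oriented Lagrangian whose Maslov homomorphism on $H_2(M,L;\mathbb Z)$ vanishes. Fix a spin structure on $L$ and put
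$$h=|\operatorname{Tors}H_1(L;\mathbb Z)|,\qquad r=b_1(L).$$
Call a tame almost complex structure $J$ *admissible* if no nonconstant $J$-holomorphic sphere meets $L$.

For admissible $J$, Fukaya [F2, §§4, 5, 7] defined a superpotential $\Psi(y)$ on $H^1(L)$. It is a series in the Novikov parameter $T$ whose coefficients are real Laurent polynomials in holonomy coordinates $y_1,\dots,y_r$. If $r=0$, then $\Psi=\sum_\beta N_\beta T^{\omega(\beta)}$, and the real numbers $N_\beta$ are invariants of $(M,L,J)$. Fukaya conjectured that they are rational and satisfy the multiple cover formula predicted by Ooguri and Vafa [OV], with integer coefficients [F2, Conjectures 8.1 and 8.2].

**Theorem A.** *Let $L$ be a rational homology sphere and $J$ admissible. Define $n_\beta$ by*
$$N_\beta=\sum_{k\alpha=\beta}\frac{n_\alpha}{k^2}.$$
*Then $n_\beta\in\mathbb Z[1/h]$. In particular all $N_\beta$ are rational, and all $n_\beta$ are integers if $L$ is an integral homology sphere.*

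**Theorem B.** *Let $L$ be arbitrary, $J$ admissible and $E>0$. After a change of the coordinates $y$ which is the identity modulo positive powers of $T$,*
$$\Psi(y)\equiv\sum_\beta n_\beta\operatorname{Li}_2\big(T^{\omega(\beta)}y^{\partial\beta}\big)\pmod{T^E},\qquad n_\beta\in\mathbb Z[1/h].$$
*For a residual set of $J$, the same numbers $n_\beta$ serve for all $E$.*

For a rational homology sphere, the spin structure determines a quadratic refinement $q:H_1(L;\mathbb Z)\to\mathbb Q/\mathbb Z$ of the linking form. Let $\mathsf T_A$ be the change of framing defined in (2.1) below.

**Theorem C.**

1. *Let $L$ be a rational homology sphere. Let $Q$ be a rational symmetric bilinear form on $H_2(M,L;\mathbb Z)$ with $\frac12Q(\beta,\beta)\equiv q(\partial\beta)$; one exists whenever this group is torsion-free. Then $\mathsf T_{-Q}\sum N_\beta x^\beta$ is an integer combination of the series $\operatorname{Li}_2(x^\beta)$.*
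2. *There are a projective Calabi–Yau threefold, a Lagrangian $\mathbb{RP}^3$ in it, an admissible $J$ and a class $\beta$ with $n_{2\beta}\in\frac14+\frac12\mathbb Z$. Thus [F2, Conjecture 8.2] is false for general rational homology spheres.*

Using a relative spin structure instead multiplies the term of class $\beta$ by a sign character [FOOO, Chapter 8], so nothing is lost by fixing a spin structure.

**Previous results.** Ionel and Parker [IP] proved the analogous Gopakumar–Vafa formula for closed curves. For discs, the results I know concern special geometries:

- Katz and Liu [KL] computed the covers of a model disc by localization.
- Yu [Y] proved integrality in all genera for outer Aganagic–Vafa branes in toric threefolds.
- The invariants of the real quintic were computed in [PSW], and integrality theorems on the mirror side are proved in [SV, SVW].

Rational versions of the disc count were given by Iacovino [I], by a different construction, and by Haney [H], under regularity hypotheses. The recent general construction of Hirschi and Hugtenburg [HH] is real-valued. Theorems A and B need no symmetry, mirror or regularity hypothesis. They concern genus zero only.

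**Method.** We localize the invariant on the space of holomorphic cycles, following the cluster method of [IP] and its cycle-theoretic forms in [DIW, P]. By induction on $d$, the failure of integrality at $d$ times an embedded disc is, up to the sign of the disc, a single constant $\nu\in\mathbb R/\mathbb Z$. We then let the boundaries of two discs cross. Invariance under this crossing forces $\nu=0$, so no multiple cover integral is ever computed.

Weighting discs by linking numbers goes back to [I, W]. The link between disc crossings and the pentagon identity appears in [EKL]. The virtual technique we use is the construction in [F1, F2] that defines the invariant; §4.2 states the properties needed.

## 2. Trees and dilogarithms

Consider series $W=\sum_{g\ne0}W_gx^g$ over a commutative monoid. In our uses, all sums below are finite in each degree. Put
$$\psi_kx^g=x^{kg},\qquad \mathsf B=\sum_{k\geq1}\frac{\mu(k)}{k^2}\psi_k,$$
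where $\mu$ is the Möbius function. Then $W=\sum_g(\mathsf BW)_g\operatorname{Li}_2(x^g)$. For a symmetric biadditive form $A$, put
$$\mathsf T_AW=\sum_{n\ge1}\frac1{n!}\sum_\Gamma\sum_{g_1,\dots,g_n}\prod_iW_{g_i}x^{g_i}\prod_{ij\in\Gamma}A(g_i,g_j),\tag{2.1}$$
where $\Gamma$ runs over the trees on $\{1,\dots,n\}$. Then
$$\mathsf T_{A+A'}=\mathsf T_A\mathsf T_{A'}.\tag{2.2}$$
To see this, expand the edge factors, contract the $A'$-edges, and use biadditivity to sum over the endpoints of the remaining edges.

For a subring $R\subset\mathbb Q$, call $A$ *even over $R$* if it takes values in $R$ and $A(g,g)\in2R$ for all $g$.

The next lemma is a form of the known integrality of framing [KS, SVW]; compare the coefficient formulas in [PSS]. We prove it in the form we need.

**Lemma 2.1.** *Let $W=\sum_{i=1}^sn_i\operatorname{Li}_2(x_i)$ with $n_i\in R$, and let $A=(A_{ij})$ be even over $R$. Then $\mathsf B\mathsf T_AW$ has coefficients in $R$.*

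*Proof.* We prove $p$-integrality for each prime $p$ not invertible in $R$. Each coefficient is a polynomial in the $n_i$, and the positive integers are dense in $\mathbb Z_p$. So we may assume that the $n_i$ are positive integers. Repeating variables, we may assume that they all equal $1$.

Write $F=\mathsf T_AW=\sum F_dx^d$. By the Euler product for $\mathsf B$, it suffices to show
$$F_d-p^{-2}F_{d/p}\in\mathbb Z_p,\tag{2.3}$$
where the second term is zero if $p\nmid d$. Setting variables to zero, we may assume that all $d_i>0$.

Put $\lambda_i=x_i\partial_iF$. Rooting the trees gives
$$\lambda_i=-\log(1-X_i),\qquad X_i=x_i\prod_j(1-X_j)^{-A_{ij}}.$$
Thus $X_i$ and $x_i\partial_i\lambda_i$ lie in $\mathbb Z_p[[x]]$, and so
$$d_i^2F_d\in\mathbb Z_p\quad\text{for all }i.\tag{2.4}$$
This proves (2.3) if $p\nmid d$.

Put $e=Ad$ and $t_j=X_j/(1-X_j)$. Changing variables from $x$ to $X$ in a formal residue gives
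$$\begin{aligned}d_1^2F_d&=\operatorname{Res}\,x^{-d}\,\mathrm d\lambda_1\wedge\mathrm d\log x_2\wedge\dots\wedge\mathrm d\log x_s\\&=[X^d]\ \prod_j(1-X_j)^{-e_j}\cdot t_1\det(\delta_{ij}-A_{ij}t_j)_{i,j\ge2}.\end{aligned}$$
Let $c_j=\prod_{0<k<d_j}(1+e_j/k)$. The coefficients of $X_j^{d_j}$ in $(1-X_j)^{-e_j}t_j$ and in $(1-X_j)^{-e_j}$ are $c_j$ and $c_je_j/d_j$. Column $j$ of the determinant depends only on $X_j$, so
$$d_1^2F_d=\det(\delta_{ij}e_j/d_j-A_{ij})_{i,j\ge2}\prod_jc_j.$$
The determinant is unchanged when $d$ is rescaled. Suppose that $p^a$, with $a\ge1$, exactly divides $\gcd(d)$. Then
$$F_d=p^{-2}F_{d/p}\,u,\qquad u=\prod_j\ \prod_{0<k<d_j,\ p\nmid k}(1+e_j/k).$$
Since $p^a$ divides each $e_j$, we have $u\equiv1+\sum_je_j\sum_k1/k\pmod{p^{2a}}$. The terms $k$ and $d_j-k$ cancel modulo $p^{2a}$.

An unpaired term occurs only if $p=2$ and $d_j/2$ is odd, in which case $a=1$. Modulo $4$, the unpaired terms then sum to
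$$\sum_je_jd_j/2=2A(d/2,d/2)\equiv0.$$
Hence $u\equiv1\pmod{p^{2a}}$ in every case. Applying (2.4) to $d/p$ gives (2.3). ∎

## 3. Holomorphic cycles

Let $\mathcal M(J)$ be the space of nonconstant unmarked stable discs. As in [F2], it includes the spheres meeting $L$, regarded as discs with collapsed boundary. A stable disc $u$ defines an integral current $[u]$. Let $\mathcal Z(J)$ be the monoid generated by these currents, with the weak topology. We call its elements *cycles*. By tameness, the support of a sum is the union of the images.

We use Gromov compactness in the following form. If $J_n\to J$ and $Z_n\in\mathcal Z(J_n)$ have bounded area, then a subsequence converges to some $Z\in\mathcal Z(J)$. Along it the supports converge and the homology classes stabilize. The areas of nonzero cycles are bounded away from zero.

For open $U\subset M$, the cycles supported in $U$ form an open submonoid $\mathcal Z_U(J)$. For $C\subset\mathcal Z(J)$, let ${\downarrow}C$ be the set of summands of elements of $C$. A compact open set $C\subset\mathcal Z(J_0)$ has a *continuation* $C_J$ for $J$ near $J_0$. It is the compact open set of $J$-cycles lying in a fixed small neighbourhood of $C$.

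### 3.1 Tubes

A *clean disc* is an embedded holomorphic disc $D$ with $D\cap L=\partial D$. It is *regular* if its linearized operator is onto. In $\mathbb C\times\mathbb C^2$, with coordinates $(z,w)$, put
$$D_0=\{|z|\le1,\ w=0\},\qquad L_0=\{(e^{i\theta},e^{-i\theta/2}v):v\in\mathbb R^2\}.$$
Fix an orientation and a spin structure on the solid torus $L_0$.

**Lemma 3.1.** *Near a clean disc $D$ there are coordinates in which $D=D_0$, $L=L_0$ as oriented spin manifolds, and $J=i$ at every point of $D$.*

*Proof.* The normal bundle pair of $D$ has rank $2$ and Maslov index $-2$, so it is isomorphic to $(\mathbb C^2,e^{-i\theta/2}\mathbb R^2)$. Embed it in $(TM,TL)$ as a complex complement to $TD$. Extend $D$ slightly, and exponentiate in a metric for which $L$ is totally geodesic.

The reflection $w_2\mapsto-w_2$ corrects the orientation if necessary. The generating loop of $SO(2)$ extends to a map $g:D_0\to SU(2)$. The change $w\mapsto g(z)w$ twists $L_0$ once, so it interchanges the two spin structures. ∎

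A *tube* around $D$ is a small set $U=\{|z|<1+\epsilon,\ |w|<\epsilon\}$ in such coordinates. It contains no nonconstant holomorphic sphere. Since $H_2(U,U\cap L)=\mathbb Z[D]$, each nonzero cycle in $U$ has a positive integer *degree*.

The summands of $dD$ are the cycles $kD$ with $k\le d$, and the only stable disc with cycle $D$ is $D$ itself. By compactness, for $J'$ near $J$, every $J'$-cycle near $D$ is therefore a single clean disc, $C^\infty$-close to $D$. If $D$ is regular, there is exactly one such disc.

For $J=i$, every nonconstant disc $(\phi,w)$ on $L_0$ covers $D_0$. Indeed $\phi w_j^2$ is real on the boundary and hence constant, and $\phi$ has a zero. The same argument shows that the index-zero normal operator $\bar\partial$ of $D_0$ is invertible.

### 3.2 Genericity

A disc is *simple* if its injective points are dense; it is then injective almost everywhere. We use Lazzarini's theorem ([La]; see [BC, Theorem 3.2.1]): the domain of a nonconstant disc is cut by a graph into finitely many pieces, each of which is a branched cover of a simple disc. So the cycle of any disc is a sum of cycles of simple discs.

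Call $J$ *good* if its simple discs are clean, regular and pairwise disjoint, and no nonconstant sphere meets $L$ or a simple disc. Then $\mathcal Z(J)$ is the free commutative monoid on the countable set of simple discs.

Call a path $J_t$ *good* if $J_t$ is good for rational $t$, and for every $t$ the simple discs define only countably many cycles.

**Lemma 3.2.** *Good structures and good paths are residual.*

*Proof.* Standard transversality, with constraints on values and first derivatives [MS, Z], applies to a simple curve. It also applies to a pair of simple curves neither of whose images contains the other, since each then has an injective point outside the other.

All indices are zero. A critical point, a double point, an interior point on $L$, and an intersection of such a pair each have negative expected dimension, so generically they do not occur. Two clean discs with nested images coincide, because the inclusion is a proper holomorphic map of discs. A sphere missing $L$ and a clean disc cannot have nested images. This proves the first claim, and hence the condition at rational $t$.

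For a generic path, the parametrized linearized operator of every non-nested pair of simple discs is onto. The sum of the two cokernels then has dimension at most one. So, at a fixed time, any two nonregular simple discs have nested images. If they have equal area, they define the same cycle. There are countably many possible areas, and regular discs are isolated. Countability follows. ∎

A countable locally compact Hausdorff space has a basis of compact open sets. This applies to $\mathcal Z(J)$ for good $J$. It also applies to $\mathcal Z_U(J_t)$, for a tube $U$, at every time of a good path.

## 4. Localizing the invariant

### 4.1 Distributions

Let $C\subset\mathcal Z(J)$ be compact and open. The function $1_C(Z+Y)$ of $(Z,Y)$ is locally constant with compact support. Hence $Z\mapsto1_C(Z+\cdot)$ is locally constant and takes finitely many values. In particular ${\downarrow}C$ is compact and open.

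Let $x_C(Z)$ be translation by $Z$ on the span of these finitely many functions. Then $x_C$ is a locally constant multiplicative map to a finite-dimensional commutative algebra. It vanishes off ${\downarrow}C$ and is nilpotent for $Z\neq0$. Moreover $1_C(Z)=(x_C(Z)1_C)(0)$ is a linear function of $x_C(Z)$.

For good $J$, a *distribution* is a finitely additive real function on compact open sets of cycles. Distributions integrate locally constant functions of compact support, and they multiply by convolution. For those with no mass at $0$, define $\psi_k$, $\mathsf B$ and $\mathsf T_A$ as in §2, with integrals in place of sums and with $A$ locally constant. The point mass $\delta_Z$ plays the role of $x^Z$. The value of any of these operations on $C$ depends only on the restriction to ${\downarrow}C$.

**Lemma 4.1.** *Let $P$ be a compact open set closed under taking summands, and suppose that $\mathsf BW$ is $R$-valued on $P$.*

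1. *If $A$ is even over $R$, then $\mathsf B\mathsf T_AW$ is $R$-valued on $P$.*
2. *If $R=\mathbb Z$ and $\lambda$ is a locally constant additive integer-valued function, then $\exp(\lambda W)$ is $\mathbb Z$-valued on $P$.*

*Proof.* Any one value involves finitely many locally constant functions on powers of $P$. Take a sufficiently fine partition of $P$, and move the mass of $\mathsf BW$ on each piece to one point of that piece. This does not change the value. So we may assume $W=\sum_in_i\operatorname{Li}_2(\delta_{Z_i})$, a finite sum with $n_i\in R$. Then (1) is Lemma 2.1, and (2) follows from
$$\exp(\lambda W)=\prod_i(1-\delta_{Z_i})^{-n_i\lambda(Z_i)}.\qquad∎$$

### 4.2 Input from Fukaya's construction

We use the Kuranishi structures and continuous families of multisections of [F1, §§3, 5, 11] and [F2, §§4, 6], always below a sufficiently large energy bound. We need three properties.

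**(V1) The disc measure.** For admissible $J$, integration over the perturbed zero-dimensional moduli spaces of unmarked discs is a finite signed measure $\rho$ on a set of smooth maps. For small perturbations it is supported close to $\mathcal M(J)$. Its mass near a regular clean disc $D$ is the orientation sign $\operatorname{sgn}D$. The perturbations with boundary marked points are pulled back by the forgetful maps, and evaluation at one boundary point is a submersion.

For a one-form $b$ on $L$ and $\beta\neq0$, integration over the fibres of the forgetful map gives
$$\langle\mathfrak m_{k,\beta}(b,\dots,b),b\rangle=\frac1{k!}\int_{u\in\beta}\Big(\oint_{\partial u}b\Big)^{k+1}\mathrm d\rho(u),$$
as in the proof of [F2, Theorem 7.1]. Since $b\wedge b=0$, Fukaya's superpotential on one-forms is
$$S(b)=\int x(u)\,e^{\oint_{\partial u}b}\,\mathrm d\rho(u)-\frac\sigma2\int_Lb\wedge\mathrm db,\tag{4.1}$$
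with $x(u)=T^{\omega(u)}$. Here $\sigma=\pm1$ is fixed by the orientation conventions. We multiply all linking numbers by $\sigma$, and its value plays no further role.

The critical point equation is $\sigma\,\mathrm db=j_b$. Here $j_b$ is the smooth closed two-form obtained by pushing $x\,e^{\oint b}$ forward under boundary evaluation.

**(V2) Homotopies.** Let $J_t$ be a path with admissible ends. Sufficiently small perturbations at the ends extend to a small perturbation over the path. Let $x$ be a locally constant function on the parametrized moduli spaces, with nilpotent values in a commutative real algebra. Suppose that $x$ is multiplicative under breaking at a boundary node and vanishes on discs with collapsed boundary. Then
$$\partial_tS_t(b)=(\mathrm dS_t)_b\big(\mathfrak c_t(b)\big).\tag{4.2}$$
Up to sign, $\mathfrak c_t(b)$ is the $\mathrm dt$-component of the push-forward of $x\,e^{\oint b}$ to $[0,1]\times L$.

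For $x=T^\omega$, this is the computation in the proof of [F2, Theorem 3.1], before the Maurer–Cartan equation is imposed. The identities it uses are Stokes' formula on the parametrized moduli spaces. That formula holds separately on each open and closed piece, so any $x$ as above may replace $T^\omega$.

**(V3) Locality.** Let $\phi:U\to U'$ be a diffeomorphism of tubes. Suppose that it carries $J$ to $J'$, and $L\cap U$ to $L\cap U'$ with orientation and spin structure. Suppose also that the stable discs of each degree in $U$ form a compact set. Then the perturbations can be chosen so that $\phi$ identifies the two measures near these discs, up to any given degree.

Indeed, these discs form open and closed parts of the moduli spaces, and they contain the factors of their boundary degenerations. In the inductive construction of [F1, §§2, 3, 5], obstruction spaces are chosen along the maps themselves. The choices on such a part are constrained only by those on its boundary factors, so they can be transported by $\phi$. The symplectic form enters only through compactness and the order of the induction.

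### 4.3 Linking forms

A *linking form* on an open set $V\subset L$ is a symmetric biadditive real function $\ell$ of disjoint one-cycles such that $\ell(\partial\Sigma,\gamma)=\sigma\,\Sigma\cdot\gamma$ for two-chains $\Sigma$ in $V$. Two linking forms differ by a symmetric bilinear form on $H_1(V)$. An orientation-preserving embedding $V\to S^3$ induces a linking form.

A framing of a knot is *even* if the induced spin structure on the knot bounds. Adding one twist changes the parity. We shall use the following fact:

> (∗) An evenly framed, integrally null-homologous link has even total self-linking number.

To prove it, compare with the framing given by a Seifert surface. That framing has total self-linking zero, and a spin surface has an even number of nonbounding boundary circles.

Call $\ell$ *even over $R$* if it is $R$-valued and $\ell(K,K')\in2R$ whenever $K'$ is an even push-off of a knot $K$. The difference of two such forms is even over $R$ in the sense of §2. By (∗), an embedding in $S^3$ preserving orientation and spin structure induces a form that is even over $\mathbb Z$.

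Let $\ell$ be a linking form on $U\cap L$ and let $C\subset\mathcal Z_U(J)$ be compact and open. Extend $1_C$ locally constantly to currents near $\mathcal Z(J)$. For a sufficiently small perturbation, put
$$N_\ell(C)=\sum_{n\ge1}\frac1{n!}\sum_\Gamma\int1_C\Big(\sum_i[u_i]\Big)\prod_{ij\in\Gamma}\ell(\partial u_i,\partial u_j)\,\mathrm d\rho^{\otimes n},\qquad n_\ell=\mathsf BN_\ell.\tag{4.3}$$
By submersivity, almost all pairs of boundaries are disjoint, and the boundaries have bounded density in $L$. The Gauss linking kernel is integrable, so integrating one leaf at a time shows that (4.3) converges absolutely. The proof of (2.2) gives
$$N_{\ell+A}=\mathsf T_AN_\ell.\tag{4.4}$$

**Lemma 4.2.** *Let $U$ be a disjoint union of tubes, and let $\ell$ be induced by an embedding $U\cap L\to S^3$. Let $J_0$ be tame and $C\subset\mathcal Z_U(J_0)$ compact and open. Then $N_\ell(C_J)$ and $n_\ell(C_J)$ are independent of the admissible $J$ near $J_0$ and of the sufficiently small perturbation.*

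*Proof.* Extend $x=x_C$ locally constantly to nearby currents. By compactness it stays multiplicative on maps close to $\mathcal M(J_0)$. Maps with $x\neq0$ lie in $U$, so none has collapsed boundary. Thus (V2) applies to paths near $J_0$.

The forms $j_b$ and $\mathfrak c_t(b)$ have compact support in $U\cap L$ and depend only on the restriction of $b$ to this set. So (4.1) and (4.2) transfer to $S^3$. There the equation $\sigma\,\mathrm db=j_b$ has a solution, unique modulo exact forms, found by iteration. By (4.2) the critical value is constant along the path.

The solution satisfies
$$\oint_\gamma b=\int\ell(\gamma,\partial u)\,x(u)\,e^{\oint_{\partial u}b}\,\mathrm d\rho(u).$$
Iterating this identity expands the first term of (4.1) as the sum over trees with a marked vertex. The second term subtracts the sum over trees with a marked edge. A tree has one more vertex than edges, so the critical value is (4.3) with $x_C$ in place of $1_C$. Since $1_C$ is a linear function of $x_C$, the number $N_\ell(C_J)$ is constant.

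For $n_\ell$, apply this to the sets $k^{-1}C=\{Z:kZ\in C\}$. ∎

Now let $J$ be good, $\ell$ any linking form, and $Z=\sum m_iD_i$ a cycle in its domain. Choose small disjoint tubes $U_i$ around the $D_i$. Embed the solid tori $U_i\cap L$ in disjoint balls of $S^3$, preserving orientation and spin structure, and let $\ell_0$ be the induced form. Trees are connected, so on cycles in $\bigcup U_i$ we have
$$N_\ell=\mathsf T_{\ell-\ell_0}N_{\ell_0},\qquad N_{\ell_0}=\sum_iN_{\ell_0}\big|_{\mathcal Z_{U_i}}.\tag{4.5}$$
In particular $N_\ell$ is a distribution independent of the perturbation.

## 5. Local integrality

**Theorem 5.1.** *If $J$ is good and $\ell$ is even over $R$, then $n_\ell$ is $R$-valued.*

Say that a distribution is $R$-valued *near $Z$* if it is so on all compact open subsets of some neighbourhood of $Z$. By compactness and additivity, it suffices to prove the theorem near every cycle. Consider the following statement.

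> $I(d)$: for every good $J$, every simple disc $D$, and every linking form near $\partial D$ that is even over $\mathbb Z$, the distribution $n_\ell$ is $\mathbb Z$-valued near $kD$ for all $k\le d$.

**Lemma 5.2.** *$I(d)$ implies Theorem 5.1 near every cycle $Z=\sum m_iD_i$ with all $m_i\le d$.*

*Proof.* For a small compact open neighbourhood $C$ of $Z$, the set ${\downarrow}C$ lies close to the finitely many summands of $Z$. By $I(d)$ and the second formula in (4.5), $n_{\ell_0}$ is integral on ${\downarrow}C$. Apply Lemma 4.1(1) to the first formula. ∎

It remains to prove $I(d)$ for all $d$. A simple disc $D$ is an isolated cycle with $n_\ell(\{D\})=\operatorname{sgn}D$, so $I(1)$ holds. **For the rest of this section, fix $d\ge2$ and assume $I(d-1)$.**

### 5.1 The defect

Let $J$ be good and $D$ simple. A cycle of degree $d$ in a tube, having a component of multiplicity at least $d$, must be $dD'$ with $D'$ of degree one. If this cycle is near $dD$, then $D'=D$. So Lemma 5.2 applies to all other cycles near $dD$. Hence the *defect*
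$$\nu(J,D)=n_\ell(C)\bmod\mathbb Z$$
is independent of the small compact open neighbourhood $C$ of $dD$. Statement $I(d)$ says that all defects vanish.

The defect is also independent of the form $\ell$, taken even over $\mathbb Z$. Indeed, on ${\downarrow}C$ write $N_\ell=W+c\,\delta_{dD}$ with $\mathsf BW$ integral. A contributing tree with a vertex $\delta_{dD}$ has no other vertex. So $\mathsf T_AN_\ell=\mathsf T_AW+c\,\delta_{dD}$ there, and Lemma 4.1(1) applies.

**Lemma 5.3.** *Let $J_0$ be tame, $D$ a clean $J_0$-disc, and $U$ a tube with $\mathcal Z_U(J_0)$ countable. Let $C$ be a small compact open neighbourhood of $dD$. For good $J$ near $J_0$, the finite sum*
$$\sum_{D':\ dD'\in C_J}\nu(J,D')$$
*is independent of $J$.*

*Proof.* The set $d^{-1}C_J$ is compact and consists of simple discs, so it is finite. Let $\ell$ come from a spin embedding $U\cap L\to S^3$. By Lemma 5.2, $n_\ell$ is integral near every point of $C_J$ other than the $dD'$. So the sum equals $n_\ell(C_J)$ modulo $\mathbb Z$. Apply Lemma 4.2. ∎

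### 5.2 The defect is universal

**Proposition 5.4.** *There is $\nu\in\mathbb R/\mathbb Z$ such that $\nu(J,D)=\operatorname{sgn}(D)\,\nu$ for all good $J$ and simple $D$.*

*Proof.* **Step 1: regular deformations.** Let $(J_t,D_t)$ be a path of regular clean discs with $J_0$ and $J_1$ good. Replace $J_t$ by a nearby good path. The discs persist, and by Lemma 5.3 the defects at the ends do not change. By the same lemma, every time has a neighbourhood on whose rational points the defect is constant. So the two ends have the same defect.

Good structures are dense. The defect therefore extends to a locally constant function on the space of all pairs $(J,D)$ with $D$ regular and clean. The sign is also locally constant on this space.

**Step 2: reduction to the normal operator.** Fix $D$ and coordinates from Lemma 3.1, and consider the tame structures equal to $i$ along $D$. The normal operator of $D$ has the form $\partial_{\bar z}+a$, with $a(z)\in\operatorname{End}_{\mathbb R}\mathbb C^2$. The disc is regular exactly when this operator is invertible.

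The Cayley transform identifies the tame structures with a convex set. Among our structures, $a$ is an affine function of the first derivative of $J$ along $D$. So those with a given $a$ form a convex subset.

For a $\mathbb C^2$-valued function $f(z,w)$, let $J_f$ be the structure whose $(1,0)$-forms are spanned by $\mathrm dz$ and the components of $\mathrm dw-f\,\mathrm d\bar z$. Its degree-one discs are the graphs of the solutions of
$$\partial_{\bar z}g=f(z,g),\qquad g(e^{i\theta})\in e^{-i\theta/2}\mathbb R^2.\tag{5.1}$$
If $f$ is $C^0$-small on a thin tube, then $J_f$ is tame there. It extends from a smaller tube to $M$, smoothly in families.

The choice $f=-a(z)w$ realizes any given $a$. So $\operatorname{sgn}(D)\,\nu(J,D)$ is a locally constant function of the invertible operator $\partial_{\bar z}+a$.

**Step 3: this function is constant.** Let $\xi\ne0$ be in the kernel of $\partial_{\bar z}+a$. By unique continuation, $\xi$ is nonzero on a dense open set. So $\dot a\mapsto\dot a\xi$ maps onto the cokernel. It follows that a generic path $a_s$ meets the noninvertible operators at finitely many times, transversally and with one-dimensional kernel.

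Consider such a time, say $s=0$. Let $\xi$ span the kernel, and let $\pi$ be a nonzero functional vanishing on the image. Choose $\Theta(z,w)$, real quadratic in $w$, and $e(z)$ with $\pi(\Theta(\cdot,\xi))=\pi(e)=1$. Put
$$f_{s,\tau}=-a_s(z)w-\Theta(z,w)+\tau e(z).$$
Lyapunov–Schmidt reduction turns (5.1), near $g=0$, into one real equation $\Phi(v,s,\tau)=0$, where $v$ is the coefficient of $\xi$. We have $\Phi(0,s,0)=0$, and at the origin
$$\Phi_v=0,\qquad\Phi_{vv}=2,\qquad\Phi_{vs}=\pi(\dot a_0\xi)\ne0,\qquad\Phi_\tau=-1.$$
The solutions form a surface with coordinates $(v,s)$. The nonregular ones form the smooth curve $\Phi_v=0$, which is transverse to both axes. Let $\nu_+$ and $\nu_-$ be the defects on its two sides. They are the defects of $D$ just before and just after $s=0$, in some order.

On the path with $s=0$ and $\tau$ varying, two discs are born at a nondegenerate fold, one on each side of the curve. Such a fold persists when we perturb the path to a good one. Lemma 5.3, applied at the fold, gives $\nu_++\nu_-=0$. The two discs have opposite signs. So the product of sign and defect does not change at $s=0$.

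**Step 4: comparison of different discs.** By Step 3 we may take $J=i$ on a tube around $D$. We may also take $J$ admissible, by perturbing it outside the tube. By §3.1, the only cycles in the tube are the $kD$. The proof of Lemma 5.3 shows that the defect is $n_\ell(\{dD\})$ modulo $\mathbb Z$.

For any two clean discs, Lemma 3.1 identifies these standard tubes, together with orientations and spin structures. By (V3), the two signs agree and the two defects agree. ∎

### 5.3 The defect vanishes

If no good structure has a simple disc, there is nothing to prove. Otherwise fix a tube $U$ on which $i$ is tame, and a form $\ell$ induced by a spin embedding $U\cap L\to S^3$.

**Constructing a crossing.** Choose a smooth family of $\mathbb C^2$-valued functions $g_t(z)$, for $|t|$ small, satisfying the boundary condition in (5.1). Require that
$$g_t(z)=z^{-1/2}(-i\log z,\ t)\quad\text{near }z=1,$$
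and that $g_0$ vanish on the closed unit disc only at $z=1$. This is possible because $\mathbb R^2\setminus0$ is connected and $\mathbb C^2\setminus0$ is simply connected.

Choose a cutoff $\chi(w)$ that vanishes near $0$ and equals $1$ near all values $g_t(z)$ with $|z|\le1$ and $z\in\operatorname{supp}\partial_{\bar z}g_t$. For small $\epsilon>0$, put
$$f_t(z,w)=\epsilon\,\chi(w/\epsilon)\,\partial_{\bar z}g_t(z).$$
The structures $J_{f_t}$ are tame. The zero section $D_1$ and the graph $D_2$ of $\epsilon g_t$ are clean discs with normal operator $\bar\partial$, so they are regular. At $t=0$ they meet in one point, with distinct tangent lines, and their boundaries cross transversally as $t$ varies.

Perturb this to a good path. The discs and the crossing persist. Let $J_*$ be the structure at the crossing time. There are good structures $J_+$ and $J_-$, arbitrarily close to $J_*$, for which the values of
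$$l=\ell(\partial D_1,\partial D_2)$$
differ by $1$. Here $D_1,D_2$ also denote the continuations of the two discs. Their signs $\varepsilon_1,\varepsilon_2$ are constant.

**Cycles near $dD_1+mD_2$.** Fix $1\le m\le d$. Let $C\subset\mathcal Z_U(J_*)$ be a small compact open neighbourhood of $dD_1+mD_2$, and let $J$ be good and close to $J_*$. By Lemma 4.2, $n_\ell(C_J)$ does not depend on $J$. We compute it modulo $\mathbb Z$.

At $J_*$ the two discs meet in a single point, so a nonconstant disc in their union lies in one of them. The summands of $dD_1+mD_2$ are therefore the cycles $a_1D_1+a_2D_2$ with $a_1\le d$ and $a_2\le m$. Each element of ${\downarrow}C_J$ is close to exactly one of these, and we call $(a_1,a_2)$ its *bidegree*. Bidegree is additive. The only cycles of bidegree $(0,0)$, $(1,0)$ and $(0,1)$ are $0$, $D_1$ and $D_2$.

Let $P_1,P_2\subset{\downarrow}C_J$ be the compact open sets of bidegrees $(*,0)$ and $(0,*)$. No simple disc occurs in both. Since $J$ is good, the unions of the supports of their elements are disjoint compact sets. Choose neighbourhoods $U_1,U_2\subset U$ of these sets with disjoint closures. Cycles in $U_1\cup U_2$ split continuously into two parts, so
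$$C'=C_J\cap(P_1+P_2)$$
is compact and open.

Suppose that a cycle of $C_J$ contains a simple disc $D'$ with multiplicity at least $d$. If $D'$ is $D_1$ or $D_2$, the cycle lies in $C'$. Otherwise $m=d$, the disc $D'$ has bidegree $(1,1)$, and the cycle is $dD'$. Let $s$ be the signed number of simple discs $D'$ with $dD'\in C_J$, so that $s=0$ if $m<d$. Lemma 5.2 and Proposition 5.4 give
$$n_\ell(C_J\setminus C')\equiv s\nu\pmod{\mathbb Z}.\tag{5.2}$$
If $m=d$, the set $d^{-1}C_J$ consists of these discs and $D_1+D_2$. By Lemma 4.2,
$$s+\varepsilon_1\varepsilon_2l=N_\ell(d^{-1}C_J)\quad\text{is independent of }J.\tag{5.3}$$

**The contribution of $C'$.** Let $W_i$ be the restriction of $N_\ell$ to cycles in $U_i$. Let $A$ be the form that equals $\ell$ between $U_1$ and $U_2$ and vanishes within each of them. It is even over $\mathbb Z$. By (4.4),
$$N_\ell=\mathsf T_A(W_1+W_2)\quad\text{on }{\downarrow}C'.$$
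Lift $\nu$ to $\hat\nu\in\mathbb R$. By Lemma 5.2 and Proposition 5.4, on $P_i$ we have
$$W_i=\widetilde W_i+\varepsilon_i\hat\nu\,\delta_{dD_i},\qquad\mathsf B\widetilde W_i\text{ integral}.$$
The point mass is absent for $i=2$ if $m<d$. Call a vertex *special* if it carries one of these point masses. For reasons of bidegree, special vertices do not contribute to $(\psi_kN_\ell)(C')$ with $k\ge2$. We sort the trees in $n_\ell(C')$ as follows.

- **No special vertex.** These contribute an integer, by Lemma 4.1(1).
- **The special vertex $dD_1$ only.** All other vertices lie in $U_2$, so only stars centred at $dD_1$ contribute. Their sum is $\varepsilon_1\hat\nu\,(\delta_{dD_1}F^d)(C')$, where $F=\exp(\lambda\widetilde W_2)$ and $\lambda(Z)=\ell(\partial D_1,\partial Z)$.
- **The special vertex $dD_2$ only.** This requires $m=d$ and gives the symmetric expression.
- **Both special vertices.** This requires $m=d$. The tree is a single edge and contributes $\varepsilon_1\varepsilon_2l\,(d\hat\nu)^2$.

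By Lemma 4.1(2), $F$ is integral on $P_2$. It has the form
$$F=1+\varepsilon_2l\,\delta_{D_2}+(\text{terms of bidegree }(0,a)\text{ with }a\ge2).$$

**Conclusion.** First take $m=1$. Then
$$n_\ell(C_J)\equiv\varepsilon_1\varepsilon_2\,l\,d\,\nu\pmod{\mathbb Z}.$$
Comparing $J_+$ with $J_-$ gives $d\nu=0$. In particular, the term with both special vertices is an integer.

Suppose that $\nu\ne0$. Let $p$ be a prime dividing its order, and now let $m$ be the largest power of $p$ dividing $d$. Raising to the $m$-th power is additive modulo $p$, so
$$F^d=(F^m)^{d/m}\equiv1+\frac dm\,\varepsilon_2l\,\delta_{mD_2}+(\text{higher bidegree})\pmod p.$$
Together with (5.2), this gives $n_\ell(C_J)\equiv k(J)\,\nu\pmod{\mathbb Z}$ for an integer $k(J)$ with
$$k(J)\equiv\begin{cases}(d/m)\,\varepsilon_1\varepsilon_2l&\text{if }m<d,\\[2pt]2\varepsilon_1\varepsilon_2l+s&\text{if }m=d\end{cases}\pmod p.$$
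Modulo $p$, the difference $k(J_+)-k(J_-)$ is $\pm d/m$ in the first case. By (5.3) it is $\pm1$ in the second. In both cases it is prime to $p$. But it annihilates $\nu$, because $n_\ell(C_J)$ does not depend on $J$. This contradicts the choice of $p$.

Hence $\nu=0$. This proves $I(d)$, and with it Theorem 5.1. ∎

## 6. Proofs of the main theorems

### 6.1 Theorems A and B

First let $J$ be good. Choose disjoint, evenly framed knots $K_1,\dots,K_r$ forming a basis of $H_1(L;\mathbb Z)$ modulo torsion. Choose them to miss the countably many boundaries of simple discs.

For a one-cycle $\gamma$ in $L\setminus\bigcup K_i$, subtract close parallel copies of the $K_i$ to obtain a cycle $\hat\gamma$ whose class is torsion. Let $\ell(\gamma,\gamma')$ be the rational linking number of $\hat\gamma$ and $\hat\gamma'$. This is a linking form with values in $\frac1h\mathbb Z$.

For a knot $K$ with even push-off $K'$, apply (∗) to $h$ parallel copies of $\hat K$. This gives $h^2\ell(K,K')\in2\mathbb Z$. So $\ell$ is even over $\mathbb Z[1/h]$.

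Let $\mathcal Z_\beta$ be the compact open set of cycles of class $\beta$. By Theorem 5.1, $n_\beta:=n_\ell(\mathcal Z_\beta)$ lies in $\mathbb Z[1/h]$. Möbius inversion gives
$$\sum_\beta N_\ell(\mathcal Z_\beta)\,x^\beta=\sum_\beta n_\beta\operatorname{Li}_2(x^\beta).\tag{6.1}$$

It remains to compare the left side with $\Psi$ modulo $T^E$. Let $\eta_i$ be closed two-forms Poincaré dual to the $K_i$. On the affine space $\int_Lb\wedge\eta_i=z_i$, the function $S$ has a critical point, unique modulo exact forms. It is found, order by order in $T$, from
$$\sigma\,\mathrm db=j_b-\sum_i\lambda_i\eta_i,$$
where the multipliers $\lambda_i$ make the right side exact. Let $\Psi_\eta$ be the critical value, and put $y_i=e^{z_i}$.

As in Lemma 4.2, $\Psi_\eta$ is a sum over trees. Its vertices carry the weights $T^{\omega(\beta)}y^{\partial\beta}$. Its edges carry the linking pairing of the boundaries, after each has been made exact by subtracting a combination of the $\eta_i$. Two choices of $\eta$ matter.

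- For harmonic $\eta_i$, this is the tree sum defining $\Psi$ in the canonical model [F2, §5]. The cubic vertices of zero energy there cancel, since $b\wedge b=0$.
- For $\eta_i$ an average of close parallel copies of $K_i$, it is the left side of (6.1), with $x^\beta=T^{\omega(\beta)}y^{\partial\beta}$. Here we use that the cycles of area at most $E$ stay away from the $K_i$, by compactness.

Join these two choices linearly by $\eta^t$. At the critical point,
$$\partial_{z_i}\Psi_{\eta^t}=\lambda_i,\qquad\partial_t\Psi_{\eta^t}=-\sum_i\Big(\int_Lb\wedge\dot\eta_i^t\Big)\,\partial_{z_i}\Psi_{\eta^t}.$$
The forms $\dot\eta^t_i$ are exact, and $b$ is closed modulo positive powers of $T$. So the vector field on the right has positive order in $T$, and its coefficients are Laurent polynomials in $y$. Its flow is the required change of coordinates.

Now let $J$ be admissible. By compactness, no sphere of area at most $E$ meets $L$ for any structure near $J$. Join $J$ to a nearby good structure by a short path. By (4.2), along this path
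$$\partial_t\Psi_\eta=\sum_i\Big(\int_L\mathfrak c_t(b)\wedge\eta_i\Big)\,\partial_{z_i}\Psi_\eta.$$
This again integrates to a change of coordinates of the required kind, which proves Theorem B.

If $r=0$ there are no coordinates. The same argument, with weights recording the class $\beta$, identifies $N_\beta$ with $N_\ell(\mathcal Z_\beta)$ for a nearby good structure. Theorem A follows from (6.1). ∎

### 6.2 Theorem C(1)

The quadratic refinement is $q([K])=\frac12\ell(K,K')\bmod\mathbb Z$, where $K'$ is an even push-off. As above we may assume that $J$ is good. Near a cycle $\sum m_iD_i$, formulas (2.2) and (4.5) give
$$\mathsf T_{-Q}N_\ell=\mathsf T_{\ell-\ell_0-Q}N_{\ell_0}.$$
The hypothesis on $Q$ says that $\ell-\ell_0-Q$ is even over $\mathbb Z$ on $\bigoplus_i\mathbb Z[D_i]$. By Theorem 5.1 and Lemma 4.1(1), $\mathsf B\mathsf T_{-Q}N_\ell$ is integral near every cycle. Evaluate it on $\mathcal Z_\beta$. ∎

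### 6.3 Theorem C(2)

**The threefold.** Let $Y$ be the blow-up of $\mathbb P^3$ at $o=[1:i:0:0]$, with exceptional divisor $\mathcal E$. Let $X$ be the quadric $\sum z_j^2=0$, which contains $o$ and misses $\mathbb{RP}^3$. Its proper transform $\widetilde X\sim2H-\mathcal E$ is very ample, and $-K_Y=2\widetilde X$. Let $f$ be a section defining $\widetilde X$.

Let $\Delta\subset Y$ be the proper transform of the half-line $\{[1:\zeta:0:0]:\operatorname{Im}\zeta\ge0\}$, with $\zeta=\infty$ included. It misses $\widetilde X$, and its boundary generates $H_1(\mathbb{RP}^3)$. Blowing up changes the Maslov indices of its two normal line bundles from $(1,1)$ to $(-1,-1)$, so $\Delta$ is regular.

For a small generic section $G$ of $\mathcal O(4\widetilde X)$, let
$$\pi:M=\{w^2=f^4+G\}\longrightarrow Y.$$
This double cover is smooth and projective, with trivial canonical bundle. It is trivial near $\mathbb{RP}^3\cup\Delta$. Let $L$ and $D$ be the lifts of $\mathbb{RP}^3$ and $\Delta$ to the sheet $w\approx f^2$. The holomorphic volume form has nearly constant phase on $L$, so the Maslov homomorphism vanishes.

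**The symplectic form.** Give $Y$ a Kähler form that is Fubini–Study outside a small neighbourhood of $\mathcal E$. Let general lines have area $2$, and let lines in $\mathcal E$ have a small irrational area $\kappa$.

Pull this form back to $M$. Add a small positive multiple of $i\partial\bar\partial(\chi|w|^2)$, where the cutoff $\chi$ equals $1$ near the ramification divisor and $0$ near $L$. The result is a Kähler form $\omega$ for which $L$ is Lagrangian.

For a relative class, let $a$ and $k$ be its intersection numbers with the pull-backs of $X$ and $\mathcal E$. Its area is $a-\kappa k$, which determines the pair $(a,k)$. Its intersection number with $\pi^*\widetilde X$ is $a-k$.

**The discs.** For the integrable structure, nonconstant spheres have $a>k$, by ampleness. Nonconstant discs have $a\ge k$ and $a\ge1$. A stable disc with $(a,k)=(1,1)$ therefore has one component, which projects to half of a real line through $o$. So it is $D$.

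Take a good $J$ near the integrable structure. By Gromov compactness, every $J$-disc of area at most $2$ has $a>k$ or $a=k\ge1$. The only cycle of type $(1,1)$ is the continuation of $D$. Hence the cycles of type $(2,2)$ are $2D$ and simple discs.

Each simple disc contributes $\pm1$ to $n_\ell$. Near $2D$, formula (4.5) gives
$$n_\ell=n_{\ell_0}+\tfrac12A(D,D)\,\delta_{2D},\qquad A=\ell-\ell_0.$$
The first term is integral by Theorem 5.1. Since $\partial D$ generates $H_1(\mathbb{RP}^3)$, we have $A(D,D)\in\frac12+\mathbb Z$. Therefore
$$n_{2[D]}\in\tfrac14+\tfrac12\mathbb Z.$$
All other classes of the same area have integral $n_\beta$. So integrality also fails for the series $\Psi$, which records only areas. ∎

## References

Numbering in [F1] and [F2] follows the arXiv versions.

- [BC] P. Biran, O. Cornea, *Quantum structures for Lagrangian submanifolds*, arXiv:0708.4221.
- [DIW] A. Doan, E. Ionel, T. Walpuski, *The Gopakumar–Vafa finiteness conjecture*, arXiv:2103.08221.
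- [EKL] T. Ekholm, P. Kucharski, P. Longhi, *Multi-cover skeins, quivers, and 3d N=2 dualities*, arXiv:1910.06193.
- [F1] K. Fukaya, *Cyclic symmetry and adic convergence in Lagrangian Floer theory*, Kyoto J. Math. 50 (2010); arXiv:0907.4219.
- [F2] K. Fukaya, *Counting pseudo-holomorphic discs in Calabi–Yau 3 fold*, Tohoku Math. J. 63 (2011); arXiv:0908.0148.
- [FOOO] K. Fukaya, Y.-G. Oh, H. Ohta, K. Ono, *Lagrangian Intersection Floer Theory: Anomaly and Obstruction*, AMS/IP, 2009.
- [H] S. Haney, *Infinity inner products and open Gromov–Witten invariants*, arXiv:2406.08693.
- [HH] A. Hirschi, K. Hugtenburg, *Open Gromov–Witten invariants in genus zero and Lagrangian cobordisms*, arXiv:2605.27122.
- [I] V. Iacovino, *Open Gromov–Witten theory on Calabi–Yau three-folds I*, arXiv:0907.5225.
- [IP] E. Ionel, T. Parker, *The Gopakumar–Vafa formula for symplectic manifolds*, Ann. of Math. 187 (2018).
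- [KL] S. Katz, C.-C. M. Liu, *Enumerative geometry of stable maps with Lagrangian boundary conditions and multiple covers of the disc*, arXiv:math/0103074.
- [KS] M. Kontsevich, Y. Soibelman, *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson–Thomas invariants*, arXiv:1006.2706.
- [La] L. Lazzarini, *Relative frames on J-holomorphic curves*, J. Fixed Point Theory Appl. 9 (2011).
- [MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.
- [OV] H. Ooguri, C. Vafa, *Knot invariants and topological strings*, Nucl. Phys. B 577 (2000).
- [P] J. Pardon, *Universally counting curves in Calabi–Yau threefolds*, arXiv:2308.02948.
- [PSS] M. Panfil, M. Stošić, P. Sułkowski, *Donaldson–Thomas invariants, torus knots, and lattice paths*, arXiv:1802.04573.
- [PSW] R. Pandharipande, J. Solomon, J. Walcher, *Disk enumeration on the quintic 3-fold*, J. Amer. Math. Soc. 21 (2008).
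- [SV] A. Schwarz, V. Vologodsky, *Integrality theorems in the theory of topological strings*, Nucl. Phys. B 821 (2009).
- [SVW] A. Schwarz, V. Vologodsky, J. Walcher, *Framing the di-logarithm (over Z)*, arXiv:1306.4298; *Integrality of framing and geometric origin of 2-functions*, arXiv:1702.07135.
- [W] J.-Y. Welschinger, *Open Gromov–Witten invariants in dimension six*, arXiv:1201.3518.
- [Y] S. Yu, *Open/closed BPS correspondence and integrality*, arXiv:2307.13542.
- [Z] K. Zehmisch, *Holomorphic jets in symplectic manifolds*, arXiv:1303.0486.
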